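# Large Bianchi solutions of the Einstein–Boltzmann system with Λ > 0, and their future stability without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove future global existence, geodesic completeness and de Sitter-like asymptotics for the Einstein–Boltzmann system with $\Lambda>0$, for arbitrarily large expanding data of Bianchi types I–VIII, and of type IX under Wald's condition. The admissible kernels include Israel particles and hard spheres, with any integrable angular dependence. We then prove that each of these solutions is future nonlinearly stable under perturbations with no symmetry. Near the vacuum solutions, stability also holds for all soft potentials $\sigma=h^{-b}$ with $0\le b<4$.

## 1. Setting and results

### 1.1 The equations

Particles have unit mass. After a constant rescaling of the metric, the distribution function and the kernel, we may take $\Lambda=3$.

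Let $G$ be a connected three-dimensional Lie group with left-invariant frame $E_i$ and dual frame $\vartheta^i$. Let $\Sigma$ be $G$, or a compact quotient $\Pi\backslash G$ by a discrete subgroup. Bianchi type I is $G=\mathbb R^3$. The spaces $H^n(\Sigma)$ are defined using words $E^I$ in the $E_i$ and left Haar measure. *Homogeneous* means that all frame components are independent of $x\in\Sigma$.

Put $\tau=e^{-t}$ for $t\ge0$, and write the spacetime metric as

$$\mathbf g=\tau^{-2}g,\qquad g=-\alpha^2d\tau^2+\hat\gamma_{ij}(\vartheta^i+\beta^id\tau)(\vartheta^j+\beta^jd\tau).\tag{1}$$

The slices have metric $\gamma=\tau^{-2}\hat\gamma$, second fundamental form $K$ and Hubble variable $H=\frac13\operatorname{tr}K$. If $\alpha=1$ and $\beta=0$, then $\mathbf g=-dt^2+\gamma$ and $K=\frac12\partial_t\gamma$.

Momenta $p\in\mathbb R^3$ are expressed in the orthonormal frame formed by the future unit normal $e_0$ and $e_i=(\gamma^{-1/2})_{ij}E_j$. We write $p^0=\langle p\rangle=(1+|p|^2)^{1/2}$ and $v=p/p^0$. The collision operator $Q=Q^+-Q^-$ is

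$$Q(f_1,f_2)(p)=\int_{\mathbb R^3}\int_{\mathbb S^2}v_M\,\sigma(h,\theta)\,[f_1(p')f_2(q')-f_1(p)f_2(q)]\,d\omega\,dq,$$

$$s=4+h^2=2+2(p^0q^0-p\cdot q),\qquad v_M=\frac{h\sqrt s}{4p^0q^0}.$$

Here $\omega$ is the direction of $p'$ in the centre-of-momentum frame, and $\theta$ is its angle with the direction of $p$ in that frame. We assume that $\sigma$ is measurable and that, for some $b\in[1,4)$,

$$0\le\sigma(h,\theta)\le(1+h^{-b})\sigma_0(\theta),\qquad\int_0^\pi\sigma_0\sin\theta\,d\theta<\infty.\tag{2}$$

The case $b=1$ includes Israel particles, $\sigma=4\sigma_0(\theta)/(hs)$, and hard spheres, $\sigma=\text{const}$. The papers [7–9] parametrize collisions by reflections. This multiplies $\sigma$ by $1/(2\sin\frac\theta2)$, so their operators also satisfy (2).

Let $\mathcal L$ be the derivative along the geodesic flow, parametrized by $t$. The Einstein–Boltzmann system is

$$\operatorname{Ric}(\mathbf g)-3\mathbf g=\hat T:=T-\tfrac12(\operatorname{tr}T)\mathbf g,\qquad T^{ac}=\int p^ap^cf\,\frac{dp}{p^0},\qquad \mathcal Lf=\alpha Q(f,f).\tag{3}$$

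Put $\rho=T^{00}$, let $S_{ij}$ be the spatial part of $T$, and let $S$ be its trace. *Initial data* are triples $(\gamma_0,K_0,f_0)$ with $f_0\ge0$ that satisfy the constraints

$$R-|K|^2+(\operatorname{tr}K)^2=2\rho+6,\qquad \operatorname{div}K-d\operatorname{tr}K=T(e_0,\cdot).$$

Fix $k>5$, and let $Z_i=p^0\partial_{p^i}$ be the Lorentz boosts. For $0<\lambda\le1$ put $w_\lambda=p^0\langle p/\lambda\rangle^k$ and

$$|f|_{n,\lambda}^2=\sum_{|J|\le n}\lambda^{2|J|}\|w_\lambda Z^Jf\|^2_{L^2_p},\qquad \|f\|_{n,\lambda}^2=\sum_{|I|+|J|\le n}\lambda^{2|J|}\|w_\lambda E^IZ^Jf\|_{L^2_{x,p}}^2.$$

These norms define a space $X^n$ of functions of $p$ and a space $Y^n$ of functions of $(x,p)$. Both are polynomially weighted Sobolev spaces, independent of $\lambda$.

### 1.2 Previous results

Lee and Nungesser [7] proved global existence and isotropization for Bianchi I and Israel particles. They assumed $H(0)<\sqrt{7/6}$ and that $f_0$ is small in an exponentially weighted norm. They obtained $|K-\gamma|_\gamma+|\hat\gamma-\gamma_\infty|=O(e^{-t})$.

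The subsequent results also require homogeneity and small data:

- [8] treats Israel particles in types I–VIII with $H(0)\le\sqrt{6/5}$, and [5] treats a scalar field in place of $\Lambda$.
- [9] treats $\sigma=h^{-b}$, $0\le b<3$, in type I with $H(0)<\sqrt{6/5}$.
- [6] treats hard interactions in type I with $\Lambda=0$.

Large data were considered in [10, 11], in an $L^1$ setting with special assumptions on the kernel, for locally rotationally symmetric Bianchi I and Robertson–Walker metrics.

Without symmetry, local existence is known under strong assumptions on the kernel [2]. There are also global results on fixed backgrounds, such as [14]. Future stability for the coupled *collisionless* system is due to Ringström [13]. The corresponding problem with collisions is stated as open in [9], and I know of no later solution.

### 1.3 New results

For a homogeneous metric $\gamma_0$, let $R_*$ be the supremum of $\max(R,0)$ over all left-invariant metrics with the same volume form. In Bianchi types I–VIII every left-invariant metric has $R\le0$ [15], so $R_*=0$.

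**Theorem 1 (large data).** *Assume (2) with $b=1$. Let $(\gamma_0,K_0,f_0)$ be homogeneous initial data with $f_0\in X^N$, $N\ge3$, $H(0)>0$ and $R_*<6$. Then (3) has a unique homogeneous classical solution $\mathbf g=-dt^2+\gamma(t)$, $0\le f\in C([0,\infty);X^N)$. It is future causally geodesically complete. For some metric $\gamma_\infty$,*

$$|K-\gamma|_\gamma+|\hat\gamma-\gamma_\infty|\le Ce^{-2t},\tag{4}$$

*and in Bianchi type I the right side can be replaced by $Ce^{-3t}$. Moreover,*

$$f\le \frac{C}{p^0\langle e^tp\rangle^{k}},\qquad\rho\le Ce^{-3t},\qquad S\le Ce^{-5t}.\tag{5}$$

*Finally, $f(t,e^{-t}\,\cdot)$ converges uniformly, at rate $e^{-(1-\eta)t}$ for every $\eta>0$.*

Put $b_*=\min(1,4-b)$. Given $N$ and $0<\eta<b_*/2$, set

$$\delta=\frac{\eta}{4N+2k+4},\qquad\lambda=\tau^{1-2\delta},\qquad\ell=\tfrac32-2(N+1)\delta.\tag{6}$$

**Theorem 2 (stability without symmetry).** *Let $N\ge5$, and let $(\bar{\mathbf g},\bar f)$ be any solution from Theorem 1 with $\bar f_0\in X^{N+1}$. Assume (2) with $b=1$; if $\bar f=0$, any $b\in[1,4)$ is allowed. There are $\varepsilon_0,C>0$ such that all initial data on $\Sigma$ with*

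$$\varepsilon:=\|\gamma_0-\bar\gamma_0\|_{H^{N+1}}+\|K_0-\bar K_0\|_{H^N}+\|f_0-\bar f_0\|_{N,1}\le\varepsilon_0$$

*launch a classical solution of (3) on $[0,\infty)\times\Sigma$ with $f\ge0$. The slices are Cauchy surfaces, the solution is future causally geodesically complete, and*

$$\|g-\bar g\|_{H^N}+\tau^{-\ell}\|f-\bar f\|_{N,\lambda}\le C\varepsilon.$$

*There is a Riemannian metric $\gamma_\infty$ on $\Sigma$ such that, uniformly in $x$,*

$$|\alpha-1|+|\beta|+|K-\gamma|_\gamma+|\hat\gamma-\gamma_\infty|\le Ce^{-(1-\eta)t}.\tag{7}$$

*The bounds (5) hold, and $f(t,x,e^{-t}P)$ converges uniformly in $(x,P)$ at rate $e^{-(b_*-\eta)t}$.*

Theorem 1 removes both smallness assumptions of [7, 8], allows angular dependence, and improves the geometric decay rates. Theorem 2 removes the symmetry assumption near each of these large solutions. Taking $\bar f=0$, it includes the stability of de Sitter space in its flat and expanding closed slicings, for a range of soft potentials larger than that of [9].

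We do not treat kernels that grow in $h$, or large $f$ when $b>1$. We assume only polynomial decay in $p$, so (5) does not contain the factor $e^{-p^0/2}$ of [7].

**Method and credit.** The main new estimate is Lemma 3. It is linear in the weighted $L^2$ norm of $f$, with coefficient $\rho$, and is uniform in the momentum scale $\lambda$. Wald's argument [15] makes $\rho$ integrable in time for data of any size. Letting $\lambda$ shrink slightly more slowly than $\tau$ makes the remaining errors integrable; a similar slowing is used in [9].

The proof of Lemma 3 is modelled on Young-type inequalities for the classical gain term [1]. A Leibniz rule for the relativistic collision operator was obtained by Cao and Li [3] and used in [6]. The gauge in Section 5 adapts Oliynyk's conformal wave gauge [12].

**Conventions.** We drop the subscript $\lambda$ from $w$ and from the norms. Constants never depend on $t$ or $\lambda$. Cauchy–Schwarz, and Sobolev's inequality on momentum balls of radius $\lambda$, give

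$$\|p^0f\|_{L^1_p}\le C\lambda^{3/2}|f|_0,\qquad \sup_pw|f|\le C\lambda^{-3/2}|f|_2,\qquad\sup_{x,p}w|f|\le C\lambda^{-3/2}\|f\|_4.\tag{8}$$

Since $\Sigma$ has bounded geometry, the usual Sobolev and Moser inequalities hold. In particular, also for Hilbert-space-valued functions,

$$\big\||\phi|\,|\psi|\big\|_{L^2(\Sigma)}\le C\|\phi\|_{H^i}\|\psi\|_{H^j}\qquad(i,j\in\mathbb N_0,\ i+j\ge2).\tag{9}$$

Local existence, positivity and propagation of the constraints are proved in Section 6.

## 2. The collision operator

We use the following standard facts [4]. The measure $d\mathfrak m=v_M\sigma\,d\omega\,dp\,dq$ is invariant under $(p,q)\leftrightarrow(p',q')$ and under $(p,p')\leftrightarrow(q,q')$. The measure $dp/p^0$ is Lorentz invariant, and $p^0Q$ is Lorentz covariant. The definitions also give

$$p^0/q^0\le s\le4p^0q^0,\qquad v_M(1+h^{-1})\le2.\tag{10}$$

**Lemma 3.** *If $b=1$, then*

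$$|Q^\pm(f_1,f_2)|_0\le C\big(|f_1|_0\|p^0f_2\|_{L^1}+|f_2|_0\|p^0f_1\|_{L^1}\big).\tag{11}$$

*For every $b\in[1,4)$,*

$$|Q^\pm(f_1,f_2)|_0+|Q^\pm(f_2,f_1)|_0\le C\lambda^{5/2-b}\big(|f_1|_0+\lambda^{3/2}\|wf_1\|_{L^\infty}\big)|f_2|_0.\tag{12}$$

*Proof.* For $Q^-$, (11) is immediate from (10). For $Q^+$, put $r=(1+\cos\theta)/2$. A computation in the centre-of-momentum frame gives the four-vector identity

$$p'=rp+(1-r)q+\sqrt{r(1-r)}\,h\,\Omega.\tag{13}$$

Here $\Omega$ runs over the unit circle in the spacelike plane orthogonal to $p$ and $q$, and $d\omega=\sin\theta\,d\theta\,d\Omega$.

*Step 1: the weight.* Let $M=\max(|p|,|q|)$. Energy conservation gives $p'^0-1\le2(\langle M\rangle-1)$, and hence $|p'|\le2M$. Applying this to (13) with $r=\frac12$ shows that the spatial part of $h\Omega$ has length at most $6M$. Therefore, for every $r$,

$$|p'|\le7(|q|+\sqrt r\,|p|).$$

The function $m=w/(p^0)^{3/4}\ge1$ is increasing in $|p|$ and satisfies $m(2p)\le Cm(p)$. Separating the cases $\sqrt r|p|\le\lambda$ and $\sqrt r|p|>\lambda$ gives $m(\sqrt r\,p)\le C+Cr^{k/2}m(p)$. Thus

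$$m(p')\le C\big(m(q)+r^{3/4}m(p)\big).$$

Use this for $r\le\frac12$. For $r\ge\frac12$, use its image under the symmetry $(p,r)\leftrightarrow(q,1-r)$ of (13). We obtain

$$w(p')\le C\Big(\frac{r\,p'^0}{p^0}\Big)^{3/4}w(p)+C\Big(\frac{(1-r)p'^0}{q^0}\Big)^{3/4}w(q).\tag{14}$$

*Step 2: a change of variables.* Fix $q$ and $r\in(0,1)$, and consider the measure $d\mu=dp/(p^0\sqrt{s(p,q)})$. In the rest frame of $q$, let $\zeta$ be the kinetic energy of $p$. There $d\mu$ is $(\zeta/2)^{1/2}d\zeta$ times the area measure on directions.

By (13), the kinetic energy of $p'$ in this frame is $r\zeta$. The image of $d\mu\,d\Omega$ under $(p,\Omega)\mapsto p'$ is rotation invariant, so it equals $2\pi r^{-3/2}d\mu$. Return to the original frame, integrate $(p^0)^{3/2}|\phi|^2$ against this identity, and use (10). This gives

$$\iint\Big(\frac{r\,p'^0}{p^0}\Big)^{3/2}|\phi(p')|^2\,d\Omega\,dp\le4\pi q^0\|\phi\|_{L^2}^2.\tag{15}$$

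*Step 3: duality.* We have

$$\int Q^+(f_1,f_2)\,w\phi\,dp=\int f_1(p)f_2(q)\,w(p')\phi(p')\,d\mathfrak m,$$

and $v_M\sigma\le2\sigma_0$ when $b=1$. Insert (14). In the first term, apply Cauchy–Schwarz in $(p,\Omega)$ and (15), and then integrate in $q$ and $\theta$. The result is at most

$$C|f_1|_0\,\|(q^0)^{1/2}f_2\|_{L^1}\|\phi\|_{L^2}.$$

The second term is symmetric. This proves (11).

*Step 4: general $b$.* On $h>\lambda$ we have $\sigma\le\lambda^{1-b}(1+h^{-1})\sigma_0$. So (11) and (8) prove (12) for this part of the kernel.

For the remaining part, computing in the rest frame of $p$ gives

$$\int_{h\le\lambda}h^{1-b}\,\frac{dq}{q^0}\le C\lambda^{4-b}.$$

By the symmetries of $\mathfrak m$, the marginals of $1_{h\le\lambda}\mathfrak m$ in each of $p,q,p'$ have Lebesgue density at most $C\lambda^{4-b}$. Use $w(p')\le Cw(p)w(q)$, put $wf_1$ in $L^\infty$, and apply Cauchy–Schwarz to $wf_2$ and $\phi$. Each gain or loss term is then bounded by $C\lambda^{4-b}\|wf_1\|_{L^\infty}|f_2|_0\|\phi\|_{L^2}$. ∎

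Differentiating the Lorentz covariance of $p^0Q$ along a boost gives

$$Z_iQ(f_1,f_2)=Q(Z_if_1,f_2)+Q(f_1,Z_if_2)-v^iQ(f_1,f_2).$$

For test functions the differentiation is justified by Lemma 3, and the estimates below extend by density. No derivative of $\sigma$ occurs. Since $Z_iv^j=\delta_{ij}-v^iv^j$, iteration produces only coefficients that are polynomials in $v$, hence bounded. Consequently

$$|Q(f_1,f_2)|_n\le C\lambda^{3/2}\sum_{i+j\le n}|f_1|_i|f_2|_j\qquad(b=1),\tag{16}$$

$$\|Q(f_1,f_2)\|_n\le C\lambda^{5/2-b}\|f_1\|_n\|f_2\|_n\qquad(n\ge4).\tag{17}$$

For (17), suppose the two factors carry $n_1\le n_2$ derivatives, with $n_1+n_2\le n$. Use (12) and (8), spending two further boosts on the factor with $n_1$ derivatives. Then (9) applies, because $n-n_1-2\ge0$ and $(n-n_1-2)+(n-n_2)\ge2$.

The same proof gives (17) when one factor is independent of $x$ and is measured in $|\cdot|_n$.

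## 3. The transport operator

Let $\nabla$ be the connection of $g$, let $\hat e_a=\tau^{-1}e_a$, and put $\varpi^i_{ac}=g(\nabla_{\hat e_a}\hat e_c,\hat e_i)$. For $P=p^ae_a$, the conformal change of connection gives

$$p^c\,\nabla^{\mathbf g}_Pe_c=\tau^2p^ap^c\nabla_{\hat e_a}\hat e_c+P(t)P-\mathbf g(P,P)\operatorname{grad}_{\mathbf g}t.$$

Here $P(t)=p^0/\alpha$, and the last term is normal to the slices. Hence, with $v^0=1$,

$$\begin{gathered}\mathcal L=\partial_t-p\cdot\partial_p+A^iE_i+B^iZ_i,\\ A^i=\tau\big(\beta^i+\alpha(\hat\gamma^{-1/2})_{ij}v^j\big),\qquad B^i=-\tau\alpha\,\varpi^i_{ac}v^av^c.\end{gathered}\tag{18}$$

The same characteristic equations hold for null geodesics, with $p^0=|p|$.

Both $A/\tau$ and $B/\tau$ are polynomials in $v$ of degree at most two. Their coefficients are smooth in $g$ and affine in $(\partial_\tau g,E_ig)$. Since $\varpi^i_{00}=\hat e_i(\log\alpha)$,

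$$B^i|_{v=0}=-\tau\,\hat e_i(\alpha).\tag{19}$$

Let $[A]_n$ and $[B]_n$ denote the sums of the norms of the coefficients in the space $\mathbb R+H^n(\Sigma)$.

**Lemma 4.** *Let $\lambda=\tau^{1-2\delta}$ with $0<\delta\le\frac14$, and let $n\ge3$. Then, in the integrated sense,*

$$\frac d{dt}\|\phi\|_n\le\Big(-\frac32+2n\delta+C\big(\lambda+[A]_n+\lambda^{-1}[B]_n\big)\Big)\|\phi\|_n+\|\mathcal L\phi\|_n.$$

*In the homogeneous case the same holds for $|\phi|_n$, for every $n\ge0$.*

*Proof.* We have $(\partial_t-p\cdot\partial_p)w\le0$ and $|Z_iw|\le C\lambda^{-1}w$. The divergence of $\mathcal L-\partial_t$ with respect to $dx\,dp$ is $-3+O([A]_3+[B]_3)$. Integration by parts therefore gives

$$\frac12\frac d{dt}\|\psi\|_0^2\le\Big(-\frac32+C[A]_3+C\lambda^{-1}[B]_3\Big)\|\psi\|_0^2+\iint w^2\psi\,\mathcal L\psi.\tag{20}$$

Apply this to $\psi=\lambda^{|J|}E^IZ^J\phi$. The basic commutators are

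$$[-p\cdot\partial_p,Z_j]=(1-|v|^2)Z_j,\qquad[Z_i,Z_j]=v^iZ_j-v^jZ_i.$$

Thus $[-p\cdot\partial_p,Z^J]$ equals $|J|(1-|v|^2)Z^J$ plus shorter words with bounded coefficients. The leading term and the time derivative of $\lambda^{|J|}$ together contribute a rate of at most

$$|J|-(1-2\delta)|J|\le2n\delta.$$

The shorter words gain a factor $\lambda$.

The commutators with $A^iE_i$ and $B^iZ_i$ are sums of terms $\mathcal P(v)(E^{I_1}c)E^{I_2}Z^{J_2}\phi$. Here $\mathcal P$ is a polynomial, $c$ is a coefficient of $A$ or $B$, and

$$|I_1|\le n,\qquad|I_2|+|J_2|\le n,\qquad|I_1|+|I_2|+|J_2|\le n+1.$$

For $A$ we have $|J_2|\le|J|$, and for $B$ we have $|J_2|\le|J|+1$. By (9), these terms contribute at most $C([A]_n+\lambda^{-1}[B]_n)\|\phi\|_n$. In the homogeneous case (9) is not needed. Summing over $I$ and $J$ proves the estimate for smooth, compactly supported $\phi$.

Characteristics satisfy $|\dot x|\le C$ and $|\dot p|\le Cp^0$ on bounded time intervals, so they do not escape to infinity. Approximating the coefficients, data and source gives the general estimate. It also gives unique solvability of the linear equation in $C_tY^n$, or $C_tX^n$, for sources integrable in time with values in that space. ∎

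The next lemma recovers the exact momentum scale $\tau$ from estimates at the scale $\lambda$.

**Lemma 5.** *Use the parameters (6). Consider a solution of (3) on $[0,\infty)\times\Sigma$ with $f\ge0$ and with $\alpha^{\pm1}$, $\hat\gamma^{\pm1}$ bounded. Suppose that, for $|v|\le1$,*

$$|A|\le C\tau,\qquad|B|\le C\tau^{1-\delta}(\tau+|v|).\tag{21}$$

*Suppose also that $f=\bar f+\phi$, where $\bar f$ is homogeneous and $|\bar f|_N+\|\phi\|_N\le C\tau^\ell$. Assume either $N\ge5$, or $N\ge3$ with $\phi=0$, and assume $\bar f=0$ if $b>1$.*

*Then (5) holds, and $f(t,x,\tau P)$ converges uniformly at rate $\tau^{b_*-\eta}$. The slices are Cauchy surfaces, and the solution is future causally geodesically complete.*

*Proof.* By (8), (16), (17) and $\lambda\ge\tau$,

$$w(|Ef|+\lambda|Zf|)\le C\tau^{-2(N+1)\delta},\qquad w|Q(f,f)|\le C\lambda^{1-b}\tau^{2\ell}\le C\tau^{4-b-4(N+1)\delta}.$$

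Let $W=p^0\langle p/\tau\rangle^k$. Since $W\le\tau^{-2k\delta}w$, we get $W|Q(f,f)|\le C\tau^{4-b-\eta}$. Also $(\partial_t-p\cdot\partial_p)W\le0$, so

$$\frac{\mathcal LW}{W}\le C\tau^{1-\delta}(\tau+|v|)\Big(1+\frac{p^0|p|}{\tau^2+|p|^2}\Big)\le C\tau^{1-\delta}.$$

Therefore

$$\mathcal L(Wf)\le C\tau^{1-\delta}Wf+C\tau^{4-b-\eta}.$$

Integration along characteristics bounds $Wf$. Since $k>5$, integration in $p$ gives the rest of (5).

At $p=\tau P$ we have

$$\partial_t[f(t,x,\tau P)]=\alpha Q(f,f)-A^iE_if-B^iZ_if.$$

Since $\tau+|v|\le2\lambda w$, the right side is $O(\tau^{4-b-\eta}+\tau^{1-(2N+3)\delta})=O(\tau^{b_*-\eta})$. This proves the convergence.

Causal curves have bounded coordinate speed and $\Sigma$ is complete, so the slices are Cauchy surfaces. Along a causal geodesic, (18) gives $dp^0/dt\le|B|p^0$, so $p^0$ is bounded. The affine parameter has $t$-derivative $\alpha/p^0\ge c>0$, and is therefore unbounded. ∎

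## 4. Proof of Theorem 1

Let $K^\sharp=\gamma^{-1}K$, with trace-free part $\mathring K$. The homogeneous evolution system is

$$\begin{gathered}\dot\gamma=2K,\qquad\mathcal Lf=Q(f,f),\\ \dot K^i{}_j=-3HK^i{}_j-R^i{}_j+S^i{}_j+\big(\tfrac12(\rho-S)+3\big)\delta^i_j.\end{gathered}\tag{22}$$

Take the maximal solution on $[0,t_*)$ given by Proposition 7. The Hamiltonian constraint and the trace of (22) give

$$|\mathring K|^2+2\rho=6(H^2-1)+R,\qquad\dot H=1-H^2-\tfrac13|\mathring K|^2-\tfrac16(\rho+S).\tag{23}$$

**Step 1: the geometry, following [15].** Put $a=(\det\gamma/\det\gamma_0)^{1/6}$. Then $\dot a=Ha$ and $R\le R_*a^{-2}$. As long as $H>0$, we have $a\ge1$ and

$$H^2\ge1-\frac{R_*}{6a^2}\ge1-\frac{R_*}6>0.$$

So $H$ stays above a positive constant, and $a$ grows exponentially. The inequality $H\ge1-R_*/(6a^2)$ then gives $a\ge ce^t$. On the other hand, $\dot H\le1-H^2\le-2(H-1)$.

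It follows that $|H-1|\le C\tau^2$ and that $a$ is comparable to $e^t$. By (23),

$$|\mathring K|^2+\rho\le C\tau^2.$$

Hence $|\partial_t\hat\gamma|_{\hat\gamma}=2|K-\gamma|_\gamma\le C\tau$. So $\hat\gamma$, $\hat\gamma^{-1}$ and $\partial_\tau\hat\gamma$ are bounded. By (18) and (19), the coefficients of $A$ and $B$ are $O(\tau)$, and (21) holds.

**Step 2: the distribution function.** Fix any $\delta\in(0,\frac14]$ and let $\lambda=\tau^{1-2\delta}$. Since $\|p^0f\|_{L^1}=\rho$, Lemma 4 and (11) give

$$\frac d{dt}|f|_0\le\big(-\tfrac32+C\tau^{2\delta}+C\rho\big)|f|_0.$$

Thus $|f|_0\le C\tau^{3/2}$, with no restriction on the size of the data. We claim that

$$|f|_n\le C\tau^{3/2-2n\delta}\qquad(0\le n\le N).\tag{24}$$

Suppose this holds for all orders below $n$. Then (16) gives

$$|Q(f,f)|_n\le C\tau^{3/2}|f|_n+C\tau^{3-2n\delta}.$$

By Lemma 4, $y=\tau^{-3/2+2n\delta}|f|_n$ satisfies $\dot y\le C\tau^{2\delta}y+C\tau^{3/2}$. So $y$ is bounded, which proves (24).

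The continuation criterion now gives $t_*=\infty$. Choosing $\delta$ as in (6), Lemma 5 gives (5), the convergence of $f$, and completeness.

**Step 3: the rates.** By (22), $\partial_t(a^3\mathring K)$ is the trace-free part of $a^3(S^i{}_j-R^i{}_j)$. We have $S^i{}_j=O(\tau^5)$ by (5). We have $R^i{}_j=O(\tau^2)$ because $\hat\gamma^{\pm1}$ are bounded. Hence $\mathring K=O(\tau^2)$.

In type I, $R^i{}_j=0$, so $\mathring K=O(\tau^3)$. Then (23) and (5) give $H-1=O(\tau^3)$. In both cases, integrating

$$\partial_t\hat\gamma=2\hat\gamma(K^\sharp-\mathrm{Id})$$

proves the stated rate in (4). ∎

Equation (22) now also gives $\partial_tK^\sharp=O(\tau^2)$. Since $\partial_t=-\tau\partial_\tau$, it follows that

$$\partial_\tau\hat\gamma=O(\tau),\qquad\partial_\tau^2\hat\gamma=O(1).\tag{25}$$

## 5. Proof of Theorem 2

We use the parameters (6). Applying (24) at order $N+1$ gives $|\bar f|_{N+1}\le C\tau^\ell$. In this section, tensor components refer to the frame $E_0=\partial_\tau,E_1,E_2,E_3$.

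### 5.1 The reduced equations

Let $D$ be the connection of $\bar g=\tau^2\bar{\mathbf g}$. By (25), its coefficients, their first derivatives and its curvature are bounded on $0<\tau\le1$. Moreover, $DE_0$ and $D^2\tau$ are $O(\tau)$.

Define

$$u=g-\bar g,\qquad\xi_\mu=u_{0\mu},\qquad \Gamma_\nu=g^{\kappa\iota}\big(D_\kappa u_{\iota\nu}-\tfrac12D_\nu u_{\kappa\iota}\big),\qquad\mathcal G=\Gamma+\frac2\tau\xi.$$

The gauge condition is $\mathcal G=0$. We solve the reduced system

$$\operatorname{Ric}(\mathbf g)_{\mu\nu}-3\mathbf g_{\mu\nu}-\nabla_{(\mu}\mathcal G_{\nu)}-\tau^{-1}\mathcal G_0\,g_{\mu\nu}=\hat T_{\mu\nu},\qquad\mathcal Lf=\alpha Q(f,f).\tag{26}$$

The background is a solution of (26).

At $\tau=1$ we prescribe $\xi=0$, $\hat\gamma=\gamma_0$, $\partial_\tau\hat\gamma=2(\gamma_0-K_0)$ and $f=f_0$. On that slice, $\partial_\tau\xi$ enters $\mathcal G_0$ as $-\frac12\partial_\tau\xi_0$ and enters $\mathcal G_i$ as $-\partial_\tau\xi_i$. So $\mathcal G=0$ determines $\partial_\tau\xi$. The resulting data satisfy $\|u\|_{H^{N+1}}+\|\partial_\tau u\|_{H^N}\le C\varepsilon$.

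Let $V=(u,E_\mu u,\xi/\tau)$. An *error* is a finite sum of terms of the schematic forms

$$c\,V,\qquad c\,VV,\qquad\tau^{-1}c\,uV.$$

Here $c=c(\tau,u)$ is smooth in $u$ near $0$, and $c$ and all its $u$-derivatives are bounded uniformly in $\tau$. We write $\equiv$ for equality up to errors. If $\|u\|_{H^N}$ is small, every error $\mathcal R$ satisfies

$$\|\mathcal R\|_{H^N}\le C\big(1+\|V\|_{H^N}+\tau^{-1}\|u\|_{H^N}\big)\|V\|_{H^N}.\tag{27}$$

**Lemma 6.** *Let $\Delta\hat T$ be $\hat T$ minus its background value. The first equation of (26) has the form*

$$-g^{\kappa\iota}E_\kappa E_\iota u_{\mu\nu}-\frac2\tau\partial_\tau u_{\mu\nu}+\frac2{\tau^2}\big(\delta^0_\mu\xi_\nu+\delta^0_\nu\xi_\mu+\bar g_{\mu\nu}\xi_0\big)\equiv2\Delta\hat T_{\mu\nu}.\tag{28}$$

*Proof.* The conformal transformation law is

$$\operatorname{Ric}(\mathbf g)-3\mathbf g=\operatorname{Ric}(g)+\frac2\tau\nabla^2\tau+\Big(\frac{\Box_g\tau}\tau-\frac{3(g^{00}+1)}{\tau^2}\Big)g.$$

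The difference tensor $\nabla-D$ is $\frac12g^{\kappa\iota}(D_\mu u_{\nu\iota}+D_\nu u_{\mu\iota}-D_\iota u_{\mu\nu})$. Subtracting the background equation from (26) leaves five contributions:

$$\begin{aligned}
\operatorname{Ric}(g)_{\mu\nu}-\operatorname{Ric}(\bar g)_{\mu\nu}-\nabla_{(\mu}\Gamma_{\nu)}&\equiv-\tfrac12g^{\kappa\iota}E_\kappa E_\iota u_{\mu\nu},\\
2\tau^{-1}(\nabla^2\tau-D^2\tau)_{\mu\nu}&\equiv\tau^{-1}(E_\mu\xi_\nu+E_\nu\xi_\mu-\partial_\tau u_{\mu\nu}),\\
-\nabla_{(\mu}(2\xi/\tau)_{\nu)}&\equiv-\tau^{-1}(E_\mu\xi_\nu+E_\nu\xi_\mu)+\tau^{-2}(\delta^0_\mu\xi_\nu+\delta^0_\nu\xi_\mu),\\
\tau^{-1}(g\,\Box_g\tau-\bar g\,\Box_{\bar g}\tau-g\,\mathcal G_0)&\equiv-2\tau^{-2}\xi_0\,\bar g,\\
-3\tau^{-2}(g^{00}+1)g&\equiv3\tau^{-2}\xi_0\,\bar g.
\end{aligned}$$

The first line is the usual wave-gauge identity. Its remainder consists of terms quadratic in $Du$ and of linear terms with bounded coefficients.

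The second line uses $g^{0\kappa}=-\delta^\kappa_0+O(u)$ and $DE_0=O(\tau)$. In the third line, the connection terms multiply $\xi/\tau$, so they are errors.

The fourth line uses $\Box_g\tau=g^{\kappa\iota}D^2_{\kappa\iota}\tau-g^{0\kappa}\Gamma_\kappa$ and $D^2\tau=O(\tau)$. The fifth uses the exact identity $g^{00}+1=g^{0\kappa}\xi_\kappa$.

Adding the five lines and multiplying by two gives (28). ∎

Put $z_{ij}=u_{ij}-(\bar\gamma_\infty)_{ij}\xi_0$, where $\bar\gamma_\infty$ is the limit metric of the background. By (4), $\bar g_{ij}-(\bar\gamma_\infty)_{ij}=O(\tau^2)$. So (28) becomes diagonal in the variables $(\xi,z)$.

Precisely, let $y$ be a component of $\xi$, with $\chi=1$, or a component of $z$, with $\chi=0$. Then

$$-g^{\kappa\iota}E_\kappa E_\iota y-\frac2\tau\pi=F,\qquad\pi:=\partial_\tau y-\frac{\chi y}\tau.$$

Here and below, $F$ denotes an error plus terms $c(\tau,u)\Delta\hat T$.

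Multiply by $\alpha^2=1+O(u)$, and set $y_j=E_jy$ and $M^{ij}=\alpha^2g^{ij}$. For small $u$, the matrix $M$ is uniformly positive definite. Using $\partial_\tau\pi=\partial_\tau^2y-\chi\pi/\tau$ and $\beta=O(u)$, we obtain

$$\begin{aligned}\partial_\tau\pi-2\beta^iE_i\pi-M^{ij}E_iy_j&=\frac{2-\chi}\tau\,\pi+F,\\ \partial_\tau y_j-E_j\pi&=\frac\chi\tau\,y_j.\end{aligned}\tag{29}$$

In addition, $\partial_\tau(\xi/\tau)=\pi_\xi/\tau$ and $\partial_\tau z=\pi_z$.

### 5.2 The energy estimate for the metric

Define

$$U^2=\sum_y\sum_{|I|\le N}\int_\Sigma\Big((E^I\pi)^2+M^{ij}E^Iy_i\,E^Iy_j\Big)+\delta\|\xi/\tau\|_{H^N}^2+\|z\|_{H^N}^2.$$

While $\|u\|_{H^N}$ is small, $U$ is equivalent to $\|V\|_{H^N}$, uniformly in $\tau$.

Apply $E^I$ to (29) and differentiate $U^2$. The top-order terms cancel after integration by parts. By (9), the commutators, the derivatives of $M$ and $\beta$, and the derivative of $\|z\|_{H^N}^2$ contribute $O((1+U)U^2)$. The explicit $1/\tau$ terms in (29) contribute nonnegatively. Keeping only the one for $\pi_\xi$, we get

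$$\partial_\tau U^2\ge\frac2\tau\|\pi_\xi\|_{H^N}^2-\frac{2\delta}\tau\|\pi_\xi\|_{H^N}\|\xi/\tau\|_{H^N}-C(1+U)U^2-CU\|F\|_{H^N}.$$

The first two terms sum to at least

$$-\frac{\delta^2}{2\tau}\|\xi/\tau\|^2_{H^N}\ge-\frac{\delta}{2\tau}U^2.$$

Using (27) and $\partial_t=-\tau\partial_\tau$, we conclude that

$$\dot U\le\Big(\frac\delta4+C\|u\|_{H^N}+C\tau(1+U)\Big)U+C\tau\|\Delta\hat T\|_{H^N}.\tag{30}$$

### 5.3 Closing the estimates

Put

$$\phi=f-\bar f,\qquad\Phi=\tau^{-\ell}\|\phi\|_N,\qquad\mathcal E=\tau^\delta U+\|u\|_{H^N}+\Phi.$$

Then $\mathcal E(0)\le C\varepsilon$. Consider a time interval starting at $0$ on which $\mathcal E\le\varepsilon_1\le1$. The constants below are independent of the interval and of small $\varepsilon_1$. Note that $U\le\tau^{-\delta}$.

*The metric.* The components $\hat T_{\mu\nu}$ are $\tau^{-2}$ times linear combinations of the moments $T^{ac}$, with coefficients smooth in $g$. By (8),

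$$\tau\|\Delta\hat T\|_{H^N}\le C\tau^{-1}\lambda^{3/2}\tau^\ell\big(\Phi+\|u\|_{H^N}\big)\le C\tau^{2-(2N+5)\delta}\mathcal E\le C\tau\mathcal E.$$

Fix $\varepsilon_1$ so small that the term $C\|u\|_{H^N}$ in (30) is at most $\delta/2$. Then

$$\frac d{dt}(\tau^\delta U)\le C\tau^{1-\delta}\mathcal E,\qquad\frac d{dt}\|u\|_{H^N}\le C\tau U\le C\tau^{1-\delta}\mathcal E.\tag{31}$$

*The distribution function.* Since $E_i\bar f=0$,

$$\mathcal L\phi=-(B-\bar B)^iZ_i\bar f+(\alpha-1)Q(\bar f,\bar f)+\alpha\big(Q(\bar f,\phi)+Q(\phi,\bar f)+Q(\phi,\phi)\big).\tag{32}$$

By (18), $[A]_N\le C\tau$ and $[B]_N\le C\tau(1+U)$. The coefficients of $B-\bar B$ have $H^N$ norm at most $C\tau U$. Since $\tau/\lambda=\tau^{2\delta}$,

$$\lambda+[A]_N+\lambda^{-1}[B]_N\le C\tau^\delta,$$

$$\|(B-\bar B)^iZ_i\bar f\|_N\le C\tau^{2\delta}U\,|\bar f|_{N+1}\le C\tau^{\ell+\delta}\mathcal E.$$

By (9), (16) and (17), the collision terms in (32) have norm at most $C\lambda^{5/2-b}\tau^{2\ell}\mathcal E$. Moreover,

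$$\lambda^{5/2-b}\tau^\ell\le\tau^{1-b}\lambda^{3/2}\tau^\ell=\tau^{4-b-(2N+5)\delta}\le\tau^{\delta}.$$

Since $\ell-\frac32+2N\delta<0$, Lemma 4 gives

$$\dot\Phi\le C\tau^\delta\mathcal E.\tag{33}$$

Adding (31) and (33) yields $\dot{\mathcal E}\le Ce^{-\delta t}\mathcal E$. Hence $\mathcal E\le C\varepsilon$. For small $\varepsilon_0$ this is less than $\varepsilon_1/2$. By continuity and Proposition 7, the solution is global, solves (3), has $f\ge0$, and satisfies $\mathcal E\le C\varepsilon$ for all $t\ge0$.

### 5.4 Asymptotics

We now have

$$\|\partial_\tau u\|_{H^N}\le C\varepsilon\tau^{-\delta},\qquad\|\xi\|_{H^N}\le C\varepsilon\tau^{1-\delta}.$$

So $u$ converges in $H^N$ at rate $\tau^{1-\delta}$. Its limit is small, so $\hat\gamma$ converges to a Riemannian metric.

Since $\xi_i=\hat\gamma_{ij}\beta^j$ and $\alpha^2=1-\xi_0+|\beta|^2_{\hat\gamma}$, both $\alpha-1$ and $\beta$ are $O(\tau^{1-\delta})$ in $C^1(\Sigma)$. With $L_\beta$ the Lie derivative,

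$$K=\alpha^{-1}\Big(\gamma-\frac1{2\tau}(\partial_\tau-L_\beta)\hat\gamma\Big).$$

These facts prove (7).

Finally, the coefficients of $B$ are $O(\tau^{1-\delta})$, and (19) gives $B|_{v=0}=O(\tau^{2-\delta})$. Thus (21) holds, and Lemma 5 proves the remaining assertions. ∎

**Remark (the constraints allow general perturbations).** Suppose $\bar f_0\neq0$. The functions $p^0,\dots,p^3$ are linearly independent on the open set $\{\bar f_0>0\}$. So there are test functions $\psi_c$ supported there with $\int p^a\psi_c\,dp=\delta^a_c$.

Take *any* sufficiently small perturbation of $(\bar\gamma_0,\bar K_0)$ in $H^{N+2}\times H^{N+1}$. The constraints can then be solved algebraically by $f_0=\bar f_0+\sum_c j^c(x)\psi_c(p)$, with the $j^c$ small in $H^N$. This $f_0$ is nonnegative, and Theorem 2 applies.

## 6. Local theory

**Proposition 7.** *Consider either of the following systems:*

1. *system (22), with $f\in X^N$, $N\ge3$ and $b=1$;*
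2. *system (26) around a background as in Theorem 2, with $(u,\partial_\tau u,\phi)\in H^{N+1}\times H^N\times Y^N$, $N\ge5$, and $\|u\|_{H^N}$ small.*

*Each has a unique maximal solution, continuous in time with values in these spaces. The solution extends past any finite time up to which the following remain true: in case 1, $\gamma^{\pm1}$, $K$ and $|f|_N$ are bounded; in case 2, the stated norms are bounded and $\|u\|_{H^N}$ is small.*

*If $f_0\ge0$, then $f\ge0$. If the constraints hold initially, and in case 2 also $\mathcal G=0$ initially, then the solution is a classical solution of (3).*

*Proof.* **Existence.** On bounded time intervals, $\tau$ and $\lambda$ are bounded below.

In case 2, multiply (28) by $\alpha^2$ and iterate. Given $(u,\phi)$, define the next iterate by solving the linear wave equation (28) and the linear transport equation (32). The principal coefficients of the wave equation, its lower-order terms, the coefficients $A,B$, and all sources are evaluated at $(u,\phi)$.

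By (8), (16), (17) and (27), the sources are bounded in $H^N\times Y^N$ on bounded sets. The standard energy estimate for linear wave equations and Lemma 4 therefore bound all iterates on a common time interval. Its length depends only on the bounds in the statement.

Differences of iterates are estimated in $H^1\times L^2\times Y^0$. Each difference of coefficients is bounded in $L^2_x$. It multiplies a factor such as $E_iE_\mu u$, $E\phi$ or $Zf$, which is bounded in $L^\infty_x$, with values in $X^0$ for the kinetic terms. Differences of collision terms are bounded by (12) and (8).

So the iteration contracts on a shorter interval, and the same estimate gives uniqueness. The limit is bounded in the high norms. It solves the linear equations with its own coefficients and sources, so it is continuous in those norms. The dependence of the existence time on the bounds gives the continuation criterion.

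Case 1 is the same, with an ordinary differential equation in place of the wave equation and with (11) and (16) for the collision terms. In both cases, Sobolev embedding and the equations give $f\in C^1$ and $g\in C^3$.

**Positivity.** Let $f_-=\max(-f,0)$. In case 2 we have $f_-\le|\phi|$, so $f_-\in Y^0$. Almost everywhere,

$$\mathcal Lf_-\le\alpha\big(Q^+(f_-,|f|)+Q^+(|f|,f_-)+Q^-(f_-,|f|)\big).$$

By (20), (12) and (8), $\frac d{dt}\|f_-\|_0^2\le C\|f_-\|_0^2$ on compact time intervals. In case 1 the same holds with $|\cdot|_0$. Hence $f_-=0$.

**Constraints and gauge.** The symmetries of $\mathfrak m$ and conservation of four-momentum give

$$(\operatorname{div}T)^c=\int p^c\,Q(f,f)\,dp=0.$$

The integrals and the integration by parts in $p$ are justified by (8) and Lemma 3. Put $\mathcal F=\operatorname{Ric}(\mathbf g)-3\mathbf g-\hat T$. The Bianchi identity gives

$$\operatorname{div}_{\mathbf g}\big(\mathcal F-\tfrac12(\operatorname{tr}\mathcal F)\mathbf g\big)=0.\tag{34}$$

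In case 1, (22) says that the spatial components of $\mathcal F$ vanish. Then (34) is a linear homogeneous system of ordinary differential equations for the remaining components. These vanish initially by the constraints, so $\mathcal F=0$.

In case 2, $\mathcal F_{\mu\nu}=\nabla_{(\mu}\mathcal G_{\nu)}+\tau^{-1}\mathcal G_0g_{\mu\nu}$. Then (34) is a linear homogeneous wave system for $\mathcal G$ with principal part $\Box_g$. On the initial slice $\mathcal G=0$, and the constraints reduce there to $\partial_\tau\mathcal G=0$. Hence $\mathcal G=0$ everywhere, and $\mathcal F=0$. ∎
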